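\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}
\newcommand{\B}{\mathscr B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
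\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}

\title[Walled Brauer algebras and zero-cycles]{Walled Brauer algebras and perverse sheaves on zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Perverse sheaves on the group of zero-cycles of a closed oriented manifold $M$ of even dimension are shown to form an abelian rigid symmetric tensor category under convolution, over any field. This gives a Springer theory for walled Brauer algebras and Brauer algebras at every integer parameter, including all non-semisimple cases, the parameter being the Euler characteristic of $M$. In characteristic zero we prove a geometric Satake equivalence: the abelian envelopes of Deligne's categories $\Rep(GL_\delta)$ and $\Rep(O_\delta)$ are the categories of all perverse sheaves on zero-cycles with coefficients in $\Z/3$ and $\Z/2$. As applications, we realize the irreducible $\gl_{m|n}$-modules of the stable range as intersection cohomology groups, and level two walled Brauer algebras as endomorphism algebras of perverse sheaves. In positive characteristic the construction produces tensor categories which cannot be obtained by interpolating supergroups.
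\end{abstract}

\maketitle

\section{Introduction}

The symmetric group $\fS_r$ is tied to the general linear group both algebraically and geometrically. The algebraic link is Schur--Weyl duality. On the geometric side, $\C\fS_r$ is the endomorphism algebra of the Springer sheaf and its irreducible modules are top homology groups of Springer fibres \cite{Spr,BM}, while the tensor category of $GL_n$-modules is a category of perverse sheaves on the affine Grassmannian \cite{MV}. For orthogonal and symplectic groups, the algebraic role of $\C\fS_r$ is taken by the Brauer algebra $\B_r(\delta)$ \cite{B}. For mixed tensors it is taken by the walled Brauer algebra $\B_{r,t}(\delta)$ of Koike \cite{Koi} and Turaev \cite{Tur}.

These algebras are most interesting when $\delta$ is an integer, since they then fail to be semisimple in large degree. Their blocks, decomposition numbers and gradings were studied in \cite{DWH,CVDM,CD,BS}, and $\B_{r,t}(m-n)$ governs the mixed tensor powers of the natural $\gl_{m|n}$-module \cite{SM,BS}. Following the work of Brundan and Stroppel \cite{BS4}, Rui and Su \cite{RS} inserted a Kac module into the mixed tensor product, and were led to affine and level two walled Brauer algebras. The algebras of all degrees together form Deligne's categories $\Rep(GL_\delta)$ and $\Rep(O_\delta)$ \cite{De}. For $\delta\in\Z$ these are not abelian. Their abelian envelopes were constructed by Entova-Aizenbud, Hinich and Serganova \cite{EHS} and by Coulembier \cite{Co}.

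One would like to know whether this theory also has a geometric side. There is an evident obstacle. By the decomposition theorem \cite{BBD}, a proper semismall map from a smooth complex variety has a semisimple Springer sheaf in characteristic zero, so it can only produce semisimple algebras. For instance, the affine Grassmannian of $GL_n$ sees only a semisimple quotient of $\B_{r,t}(n)$. The arc algebras of \cite{BS} relate individual blocks to Grassmannians, but only up to Morita equivalence and without the tensor product.

We get around the obstacle by leaving complex algebraic geometry. Let $M$ be a closed oriented manifold of even dimension, let $\Gamma$ be an abelian group, and let $\Gamma[M]$ be the Dold--Thom group \cite{DT} of finite sums $\sum\gamma_ix_i$ with $\gamma_i\in\Gamma$ and $x_i\in M$. It is stratified by the multiset of coefficients. We prove that its perverse sheaves form a tensor category under convolution, over any field (cf.~Theorem~\ref{tensor}). Now let $\dim M$ be divisible by $4$. The part of the Springer resolution is played by the map
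\[
M^r\times M^t\longrightarrow\Z[M],\qquad (x,y)\longmapsto x_1+\cdots+x_r-y_1-\cdots-y_t .
\]
The endomorphism algebra of its Springer sheaf is $\B_{r,t}(\delta)$ with $\delta=\chi(M)$, for all $r,t$ and over any field. Walled Brauer diagrams are the fundamental classes of the components of the Steinberg space, and cell modules come from the top homology of the fibres. Brauer algebras arise in the same way from $\Z/2[M]$ (cf.~Theorem~\ref{springer}).

Our main result determines the whole category in characteristic zero, for $M$ simply connected. The perverse sheaves on $\Z/3[M]$ and on $\Z/2[M]$ form precisely the abelian envelopes of $\Rep(GL_\delta)$ and $\Rep(O_\delta)$, and every integer $\delta$ occurs (cf.~Theorem~\ref{satake}). The proof does not assume that these envelopes exist. If $m$ and $n$ are the sums of the even and the odd Betti numbers of $M$, then hypercohomology takes values in $\gl_{m|n}$-modules. It turns the Springer action into mixed super Schur--Weyl duality. Combining this with the stabilization theorem of \cite{EHS}, we identify the irreducible $\gl_{m|n}$-modules of the stable range with intersection cohomology groups (cf.~Theorem~\ref{super}). The level two algebras of Rui and Su with integral typical parameters also become endomorphism algebras of perverse sheaves (cf.~Theorem~\ref{leveltwo}). In characteristic $p$ we do not identify the category algebraically. We do show that for $\Gamma=\Z/p$ it is not Frobenius exact, so that it is not an interpolation of supergroups (cf.~Theorem~\ref{frob}).

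Convolution of perverse sheaves on commutative algebraic groups is a known source of Tannakian categories in which dimension is Euler characteristic; see Gabber and Loeser \cite{GaL} for tori, and Weissauer \cite{W} and Kr\"amer and Weissauer \cite{KW} for abelian varieties. Our construction is modelled on theirs, with a free abelian group in place of the algebraic group. A difference is that no negligible objects have to be discarded. Exactness of convolution follows from a semismallness estimate, as in \cite{MV}, and the formula for duals is the usual one \cite{BD}. Perverse sheaves on zero-cycles in $\C$ and on symmetric powers of $\C^2$ have been described, as abelian categories, by Kapranov and Schechtman \cite{KaS} and by Braden and Mautner \cite{BrM}. A different Satake equivalence involving supergroups, based on the mirabolic Grassmannian, is proved in \cite{BFGT}.

Section~2 constructs the tensor category, and Section~3 computes the morphisms between Springer sheaves. The Satake equivalence is proved in Section~4. Section~5 deals with $\gl_{m|n}$ and level two walled Brauer algebras, and Section~6 with positive characteristic.

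\section{The group $\Gamma[M]$ and its perverse sheaves}

In this section $\kk$ is any field, $\Gamma$ is an abelian group, and $M$ is a compact connected oriented smooth manifold without boundary, of dimension $2d>0$. We fix a realization of $M$ as a real algebraic set, which exists by the Nash--Tognoli theorem \cite[Chapter~14]{BCR}. Homology has coefficients in $\kk$, and all functors on sheaves are derived. By a \emph{tensor category} we mean a $\kk$-linear abelian rigid symmetric monoidal category with objects of finite length, finite dimensional morphism spaces and $\End(\one)=\kk$.

Let $\Gamma[M]$ be the group of finitely supported functions $z:M\to\Gamma$, written as sums $\sum\gamma_ix_i$. Let $|z|$ be the cardinality of $\supp z$. A \emph{word} is a sequence $a=(a_1,\dots,a_n)$ of nonzero elements of $\Gamma$, possibly empty. We put $|a|=n$, write $\fS_a\subset\fS_n$ for the stabilizer of $a$, and define
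\[
\pi_a:M^n\to\Gamma[M],\quad x\mapsto\sum_i a_ix_i,\qquad X_a=\pi_a(M^n),\qquad S_a=\pi_a(\Conf_nM).
\]
Here $\Conf_nM$ is the space of $n$-tuples of distinct points. The sets $S_a$, with $a$ taken up to order, partition $\Gamma[M]$ and are called \emph{strata}. The set $X_a$ is the union of $S_a$ and finitely many $X_b$ with $|b|<|a|$.

Call a subset $X\subset\Gamma[M]$ \emph{bounded} if it is a finite union of sets $X_a$. It is the quotient of $\coprod_aM^{|a|}$ by an equivalence relation. This relation is closed and semialgebraic, because the locus $\pi_a(x)=\pi_b(y)$ is a finite union of sets defined by equalities of coordinates. By \cite{Br}, the quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation is a compact semialgebraic set, with semialgebraic quotient map. We give $X$ this structure. Then $S_a\cong\Conf_nM/\fS_a$ is a connected oriented manifold of dimension $2d|a|$, open and dense in $X_a$.

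Inclusions of bounded sets are continuous and semialgebraic. So are the maps $\Gamma[M]\to\Gamma'[M]$ induced by homomorphisms $\Gamma\to\Gamma'$, when restricted to bounded sets. These include $\iota(z)=-z$ and
\[
\add:\Gamma[M]\times\Gamma[M]=(\Gamma\oplus\Gamma)[M]\longrightarrow\Gamma[M].
\]

Let $\cD$ be the union, over all bounded $X$, of the bounded derived categories of semialgebraically constructible sheaves of $\kk$-vector spaces on $X$. We use the standard properties of the six operations and of Verdier duality $\DD$ in this setting \cite{KS,Sch}. The \emph{convolution}
\[
A*B=\add_*(A\boxtimes B)
\]
makes $\cD$ a symmetric monoidal category. Its unit is the skyscraper $\one=\kk_0$, and every skyscraper $\kk_z$ is invertible. Since supports are compact, $\DD(A*B)\cong\DD A*\DD B$ naturally. Call $A\in\cD$ \emph{smooth} if its cohomology sheaves are locally constant on each stratum.

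\begin{lemma}\label{smooth}
Smoothness is preserved by $\DD$, by direct image along the map induced by a homomorphism $\Gamma\to\Gamma'$, and by convolution.
\end{lemma}

\begin{proof}
Diffeomorphisms of $M$ act on $\Gamma[M]$. They preserve strata and commute with the maps induced by homomorphisms. Let $(g_u)_{u\in U}$ be a smooth family of diffeomorphisms, parametrized by an open cube $U\ni0$, with $g_0=1$. For a bounded set $X$ containing the support of $A$, let $\pr:U\times X\to X$ be the projection and let $h$ be the homeomorphism $(u,z)\mapsto(u,g_uz)$ of $U\times X$. We claim that $A$ is smooth if and only if
\begin{equation}\label{isotopy}
h^*\pr^*A\cong\pr^*A\quad\text{for every such family.}
\end{equation}
If $A$ is smooth, then the cohomology sheaves of $h^*\pr^*A$ are locally constant on the fibres of $\pr$. By \cite[Proposition~2.7.8]{KS} this complex is pulled back from $X$, and restriction to $u=0$ gives \eqref{isotopy}. Conversely, let $z\in S_a$. Using flows supported in disjoint balls around the points of $\supp z$, choose a family such that $u\mapsto g_uz$ is a homeomorphism onto a neighbourhood of $z$ in $S_a$. Restricting \eqref{isotopy} to $U\times\{z\}$ shows that $A$ has constant cohomology sheaves on this neighbourhood.

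Condition \eqref{isotopy} is preserved by $\DD$, since $\pr^!\cong\pr^*[\dim U]$. It is preserved by the direct images in question, by proper base change. Finally, each stratum of $(\Gamma\oplus\Gamma)[M]$ lies in a product of two strata. So if $A$ and $B$ are smooth, then so are $A\boxtimes B$ and $A*B$.
\end{proof}

If $j$ is the inclusion of a locally closed union of strata in a bounded set, then $j^*$ and $j_!$ preserve smoothness. By Lemma~\ref{smooth}, so do $j^!$ and $j_*$. Hence the gluing construction of \cite[\S1.4, \S2.1]{BBD} gives a t-structure on smooth complexes, with the following heart.

\begin{definition}
A smooth complex $A$ is \emph{perverse} if both $A$ and $\DD A$ satisfy
\begin{equation}\label{support}
\cH^i(A)_z=0\quad\text{for all }z\in\Gamma[M]\text{ and }i>-d|z|.
\end{equation}
The category of perverse sheaves is denoted by $\cP=\cP(\Gamma[M])$.
\end{definition}

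Thus $\cP$ is abelian, its objects have finite length, and $\Ext^1_\cP(A,B)=\Hom_\cD(A,B[1])$. Its simple objects are the intermediate extensions of $L[d|a|]$, where $L$ is an irreducible local system on a stratum $S_a$.

\begin{proposition}\label{exact}
If $A,B\in\cP$, then $A*B\in\cP$.
\end{proposition}

\begin{proof}
By Lemma~\ref{smooth} and duality, it is enough to verify \eqref{support}. The stalk of $A*B$ at $z$ is the cohomology of $A\boxtimes B$ on a compact semialgebraic set of pairs $(u,z-u)$. Write $u=u_0+w$, where $u_0$ is supported in $\supp z$ and $w$ is supported away from it. Fixing $u_0$ and $j=|w|$ cuts this set into finitely many semialgebraic pieces. Such a piece has dimension at most $2dj$, and on it
\[
|u|+|z-u|=|u_0|+|z-u_0|+2j\ge|z|+2j .
\]
So on this piece $A\boxtimes B$ lies in degrees at most $-d|z|-2dj$. Choose a triangulation compatible with the pieces. On each open simplex, the compactly supported cohomology of $A\boxtimes B$ vanishes above degree $-d|z|$. Filtering by skeleta gives the result.
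\end{proof}

\begin{proposition}\label{dual}
Every $A\in\cD$ is dualizable, with dual $A^\vee=\DD\iota^*A$.
\end{proposition}

\begin{proof}
Base change and Verdier duality give isomorphisms, natural in $C\in\cD$,
\begin{equation}\label{pairing}
\Hom(C*A,\one)\cong\big(\cH^0(C*A)_0\big)^*\cong H^0(C\otimes\iota^*A)^*\cong\Hom(C,A^\vee).
\end{equation}
Let $\varepsilon:A^\vee*A\to\one$ correspond to the identity of $A^\vee$. Then the inverse of \eqref{pairing} is $g\mapsto\varepsilon\circ(g*1_A)$. Applying \eqref{pairing} to $\iota^*A$ and then applying $\DD$, we obtain an isomorphism, natural in $B$,
\[
\psi_B:\Hom(A,B)\cong\Hom(\DD B,\DD A)\cong\Hom(\DD B*\iota^*A,\one)\cong\Hom(\one,B*A^\vee).
\]
We also have the natural map
\[
\theta_B:\Hom(\one,B*A^\vee)\to\Hom(A,B),\qquad\eta\mapsto(1_B*\varepsilon)\circ(\eta*1_A).
\]
By Yoneda's lemma, $\theta_B\psi_B$ is composition with an endomorphism $c$ of $A$ which does not depend on $B$. If $B$ is invertible, then $\theta_B$ is bijective, by \eqref{pairing} with $C=B^{-1}$. Take $B=\kk_z[i]$. Then $\Hom(A,B)$ is dual to $\cH^{-i}(A)_z$, so $c$ is bijective on all stalks. Hence $c$ is an isomorphism, and every $\theta_B$ is bijective.

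Put $\eta=\theta_A^{-1}(1_A)$. This gives one of the two zigzag identities. It implies that $g=(\varepsilon*1_{A^\vee})\circ(1_{A^\vee}*\eta)$ satisfies $\varepsilon\circ(g*1_A)=\varepsilon$. So $g=1$ by \eqref{pairing}, which is the other identity.
\end{proof}

\begin{theorem}\label{tensor}
The category $\cP(\Gamma[M])$ is a tensor category under convolution. The dimension of an object $A$ is the image in $\kk$ of $\sum_i(-1)^i\dim H^i(A)$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions~\ref{exact} and~\ref{dual}, because $\DD$ and $\iota^*$ preserve $\cP$. Morphism spaces are finite dimensional because supports are compact. By the K\"unneth formula, hypercohomology $H^*$ is a symmetric monoidal functor to graded vector spaces with the Koszul sign rule. It therefore preserves dimensions.
\end{proof}

\section{Springer sheaves for walled Brauer algebras}

From now on $d$ is even, and $\delta$ denotes the image of $\chi(M)$ in $\kk$. The field $\kk$ is still arbitrary. Our aim in this section is to compute all morphisms between the \emph{Springer sheaves}
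\[
V_a=(\pi_a)_*\kk_{M^n}[dn]=V_{a_1}*\cdots*V_{a_n},\qquad a=(a_1,\dots,a_n).
\]
For a single letter $\gamma$, the complex $V_\gamma$ is the shifted constant sheaf on the closed stratum $S_\gamma\cong M$. So $V_a\in\cP$ by Proposition~\ref{exact}.

\begin{definition}
A \emph{diagram} $a\to b$ between two words is a perfect matching on the letters of $a$ and $b$, with the following properties. A string from $a$ to $b$, called a \emph{through string}, joins equal letters. Any other string joins two letters with sum zero. Let $\B_\Gamma(\delta)$ be the symmetric monoidal category whose objects are words and whose morphism space $\B(a,b)$ has the diagrams as a basis. Diagrams are composed by stacking, each closed loop being replaced by $\delta$.

A \emph{cap diagram} $a\to b$ is a diagram with $|b|$ through strings. The span of the other diagrams is denoted by $J(a,b)$.
\end{definition}

If $a=(\gamma^r,(-\gamma)^t)$ with $2\gamma\ne0$, then $\B(a,a)=\B_{r,t}(\delta)$. If $a=(\gamma^r)$ with $2\gamma=0$, then $\B(a,a)=\B_r(\delta)$. In general, $\B_\Gamma(\delta)$ is the tensor product of one oriented Brauer category for each pair $\{\gamma,-\gamma\}$ with $2\gamma\neq0$, and one Brauer category for each $\gamma$ of order two. By \cite[\S9, \S10]{De}, a linear symmetric monoidal functor on it is specified by a dual pair of objects of dimension $\delta$ for each factor of the first kind, and an object of dimension $\delta$ with a symmetric self-duality for each factor of the second kind.

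By base change, $\Hom(V_a,\one)=H_{d|a|}(\pi_a^{-1}(0))$. For $a=(-\gamma,\gamma)$ the fibre is the diagonal of $M^2$, and we let $\varepsilon_\gamma:V_{-\gamma}*V_\gamma\to\one$ be its fundamental class. As $V_\gamma^\vee\cong V_{-\gamma}$ is simple, this nonzero pairing is a duality. The symmetry takes $\varepsilon_\gamma$ to $\varepsilon_{-\gamma}$, because $d$ is even and the exchange of factors fixes the diagonal pointwise. By Theorem~\ref{tensor}, $\dim V_\gamma=\delta$. We obtain a symmetric monoidal functor
\[
\Phi:\B_\Gamma(\delta)\longrightarrow\cP,\qquad a\longmapsto V_a .
\]

Fix words $a,b$ and a point $y\in\Conf_{|b|}M$. Put
\[
z=\pi_b(y),\qquad F=\pi_a^{-1}(z),\qquad N=d(|a|-|b|).
\]
For a cap diagram $D:a\to b$, let $F_D\subset F$ be given by the equations $x_i=y_j$ for the through strings $\{i,j\}$ and $x_i=x_{i'}$ for the other strings $\{i,i'\}$. It is a copy of $M^l$ with $l=(|a|-|b|)/2$, and so has dimension $N$.

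\begin{lemma}\label{fibre}
We have $\dim F\le N$, and the classes $[F_D]$ of the cap diagrams form a basis of $H_N(F)$. If $M$ is simply connected, then $H_{N-1}(F)=0$.
\end{lemma}

\begin{proof}
Let $x\in F$. Every $y_j$ occurs among the coordinates of $x$. Any other point which occurs does so at least twice, since its coefficients must cancel. So at most $l=(|a|-|b|)/2$ points outside $\supp z$ occur. Let $F^\circ$ be the open subset where exactly $l$ occur. It is the disjoint union, over the cap diagrams $D$, of dense open subsets $\Conf_l(M\setminus\supp z)$ of $F_D$. These are connected oriented manifolds. The complement of $F^\circ$ has dimension at most $2d(l-\frac12)\le N-2$.

Therefore $H^N_c(F^\circ)\to H^N(F)$ is bijective and $H^{N-1}_c(F^\circ)\to H^{N-1}(F)$ is surjective. The first fact gives the basis. For the last assertion, Poincar\'e duality gives $H_c^{N-1}(F^\circ)=H_1(F^\circ)$. Each component of $F^\circ$ is obtained from $M^l$ by removing closed submanifolds of codimension $2d\geq4$, and is thus simply connected when $M$ is.
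\end{proof}

A morphism $f:V_a\to V_b$ induces a map
\[
H^N(F)=\cH^{-d|b|}(V_a)_z\longrightarrow\cH^{-d|b|}(V_b)_z=H^0(\pi_b^{-1}(z)).
\]
Composing it with evaluation at $y$ defines a class $\mathrm{cl}(f)\in H_N(F)$.

\begin{lemma}\label{class}
For a diagram $D:a\to b$, the class $\mathrm{cl}(\Phi(D))$ is $\pm[F_D]$ if $D$ is a cap diagram, and is zero otherwise.
\end{lemma}

\begin{proof}
If $D$ is not a cap diagram, then $\Phi(D)$ factors through some $V_c$ with $|c|<|b|$, and $V_c$ has zero stalk at $z$.

The assertion holds by definition for the identity of $b$ and for $\varepsilon_\gamma$. For $A,A'\in\cD$, restriction to the point $(z,0)$ of $\add^{-1}(z)$ gives a natural map $(A*A')_z\to A_z\otimes A'_0$. For $A=V_a$ and $A'=V_{a'}$, this is restriction in cohomology along
\[
\pi_a^{-1}(z)\times\pi_{a'}^{-1}(0)\subset\pi_{aa'}^{-1}(z).
\]
By naturality, for $f:V_a\to V_b$ and $f':V_{a'}\to\one$ the class $\mathrm{cl}(f*f')$ is the image of $\mathrm{cl}(f)\times\mathrm{cl}(f')$. This proves the assertion for $1_{V_b}*\varepsilon_{\gamma_1}*\cdots*\varepsilon_{\gamma_l}$. Every cap diagram is obtained from one of these by composing with a permutation. The symmetry of $\cD$ acts on the homology of the fibres by the corresponding permutation of the factors of $M^{|a|}$, so the general case follows.
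\end{proof}

\begin{theorem}\label{springer} {\rm(Springer theory)}
Let $\kk$ be any field.
\begin{enumerate}
\item The functor $\Phi$ is fully faithful. In particular, for all $r,t\ge0$ and $\gamma\neq0$,
\begin{align*}
\End(V_\gamma^{*r}*V_{-\gamma}^{*t})&\cong\B_{r,t}(\delta)&&\text{if }2\gamma\ne0,\\
\End(V_\gamma^{*r})&\cong\B_r(\delta)&&\text{if }2\gamma=0.
\end{align*}
\item The algebra $\B(a,a)$ is identified with $H_{2d|a|}(M^{|a|}\times_{\Gamma[M]}M^{|a|})$. Up to sign, the diagrams are the fundamental classes of the top dimensional components.
\item For $z\in S_b$ there is an isomorphism of right $\B(a,a)$-modules
\[
\B(a,b)/J(a,b)\cong H_{d(|a|-|b|)}(\pi_a^{-1}(z)).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Lemmas~\ref{fibre} and~\ref{class} show that $\mathrm{cl}\circ\Phi$ induces the bijection in (3). It commutes with composition on the right by construction. When $b$ is empty, this says that $\Phi:\B(a,\varnothing)\to\Hom(V_a,\one)$ is bijective. Since $\B_\Gamma(\delta)$ is rigid and $\Phi$ is monoidal, (1) follows. Part (2) is the case of the word $(a,-a)$ and the point $z=0$.
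\end{proof}

The cell modules of $\B(a,a)$ are obtained by tensoring $\B(a,b)/J(a,b)$ over $\kk\fS_b$ with Specht modules \cite{CVDM,DWH}. Thus all of them are realized by (3).

\begin{example}\label{manifolds}
For $\Gamma=\Z$ and $a=(1,-1)$, the map $\pi_a$ collapses the diagonal of $M\times M$ to a point. The relation $e_1^2=\delta e_1$ in $\B_{1,1}(\delta)$ expresses the fact that the diagonal has self-intersection number $\chi(M)$.

The connected sum of $i$ copies of $\mathbb{HP}^2$ and $j$ copies of $S^3\times S^5$ is a simply connected $8$-manifold. Its even Betti numbers add up to $2+i$ and its odd ones to $2j$. So every integer is the Euler characteristic of an admissible simply connected $M$, which may be chosen with arbitrarily large Betti sums.
\end{example}

\section{Geometric Satake equivalence for Deligne categories}

In this section $\kk$ has characteristic zero and $M$ is simply connected, so $\delta=\chi(M)$ is an integer. We shall describe all of $\cP$ in terms of diagrams.

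Since $\Conf_nM$ is simply connected, $\pi_1(S_a)=\fS_a$. Let $\Lambda$ be the set of families of partitions $\lambda=(\lambda^\gamma)_{\gamma\ne0}$ with $|\lambda|=\sum|\lambda^\gamma|$ finite. The \emph{type} of $\lambda$ is a word $a$ in which each $\gamma$ occurs $|\lambda^\gamma|$ times. Let $L_\lambda$ be the corresponding product of Specht modules, regarded also as a local system on $S_a$. Let $\IC(\lambda)$ be the intermediate extension of $L_\lambda[d|\lambda|]$. These are all the simple objects of $\cP$, and $\DD\IC(\lambda)\cong\IC(\lambda)$.

For a word $b$, put $\cH_b(A)=\cH^{-d|b|}(A)|_{S_b}$. By \eqref{support} this is a right exact functor from $\cP$ to local systems on $S_b$. The local system $R_b=\cH_b(V_b)$ is the regular one, and evaluation at $y$ identifies $\Hom(L,R_b)$ with $L_z^*$ for every local system $L$. So Theorem~\ref{springer}(3) says that $\cH_b\circ\Phi$ induces an isomorphism
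\begin{equation}\label{cell}
\B(a,b)/J(a,b)\cong\Hom(\cH_b(V_a),R_b).
\end{equation}

Let $\cT\subset\cP$ be the full subcategory of direct summands of finite sums of Springer sheaves. By Theorem~\ref{springer}(1), it is the additive Karoubi envelope of $\B_\Gamma(\delta)$.

\begin{lemma}\label{ext}
If $T,T'\in\cT$, then $\Ext^1_\cP(T,T')=0$.
\end{lemma}

\begin{proof}
By rigidity, $\Hom(V_a,V_b[1])=\Hom(V_c,\one[1])$ with $c=(a,-b)$. This space is $H_{d|c|-1}(\pi_c^{-1}(0))$, which vanishes by Lemma~\ref{fibre}.
\end{proof}

\begin{lemma}\label{tilting}
Let $\lambda\in\Lambda$ have type $a$. Up to isomorphism, $V_a$ has a unique indecomposable summand $T(\lambda)$ whose restriction to $S_a$ is $L_\lambda[d|\lambda|]$. We have $\DD T(\lambda)\cong T(\lambda)$, and every indecomposable object of $\cT$ is of this form.
\end{lemma}

\begin{proof}
By \eqref{cell}, restriction to $S_a$ is a surjection $\End(V_a)\to\End(R_a)=\kk\fS_a$ with kernel $J(a,a)$. Hence an indecomposable summand of $V_a$ restricts either to zero or to an indecomposable, and thus irreducible, local system. Suppose two such summands have isomorphic nonzero restrictions. Mutually inverse isomorphisms between the restrictions lift to morphisms whose composites are not nilpotent, and are therefore invertible. This proves existence and uniqueness. Self-duality follows, as $\DD V_a\cong V_a$.

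If an indecomposable summand restricts to zero, then its idempotent lies in $J(a,a)$. It is then a summand of some $V_c$ with $|c|<|a|$, and induction on $|a|$ finishes the proof.
\end{proof}

Put $\delta_\gamma=\delta$ if $2\gamma\ne0$, and $\delta_\gamma=\delta-1$ otherwise. For a word $a$, define
\[
C_a=\sum_i\delta_{a_i}+2\sum_{i<j}(s_{ij}-e_{ij})\in\B(a,a).
\]
Here $s_{ij}$ is the transposition of $i$ and $j$ if $a_i=a_j$, and $e_{ij}$ joins $i$ to $j$ in both rows if $a_i=-a_j$; in the other cases they are zero. For walled Brauer algebras this is, up to normalization, the central element used in \cite[(3.4)]{RS}. We have
\begin{equation}\label{casimir}
DC_a=C_bD\quad\text{for every diagram }D:a\to b .
\end{equation}
Indeed, this is a polynomial identity in $\delta$, so it suffices to check it when $\delta$ is a large positive integer. In that case the diagrams $a\to b$ are linearly independent homomorphisms between tensor modules for a product of copies of $\gl_\delta$ and $\mathfrak{so}_\delta$, and $C_a,C_b$ are the actions of the Casimir element.

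The elements $e_{ij}$ act by zero on $R_a$. So $C_a$ acts on its $L_\lambda$-isotypic part by the scalar
\[
c(\lambda)=\sum_\gamma\sum_{(i,j)\in\lambda^\gamma}\big(\delta_\gamma+2(j-i)\big),
\]
where $(i,j)$ is the box in row $i$ and column $j$. Consequently $c(\lambda)$ is the only eigenvalue of $C_a$ on $T(\lambda)$.

We write $\nu\subset\mu$ if $\nu^\gamma\subset\mu^\gamma$ for all $\gamma$. Call $\mu$ \emph{isolated} if $c(\nu)\ne c(\mu)$ for every $\nu\subsetneq\mu$. The next lemma adapts the content argument of \cite{DWH,CVDM}.

\begin{lemma}\label{isolated}
If $T(\mu)\not\cong\IC(\mu)$, then some $\IC(\nu)$ with $|\nu|<|\mu|$ is both a subobject and a quotient of $T(\mu)$, and $\mu$ is not isolated.
\end{lemma}

\begin{proof}
Let $a$ be the type of $\mu$. As $T(\mu)$ is not the intermediate extension, it has a simple subobject or quotient $\IC(\nu)$ supported on $X_a\setminus S_a$. By self-duality it has both. Let $b$ be the type of $\nu$. By right exactness, $L_\nu$ occurs in $\cH_b(T(\mu))$.

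Let $W$ be the $L_\nu$-isotypic part of \eqref{cell} for the left action of $\fS_b$, and let $e\in\B(a,a)$ be an idempotent with image $T(\mu)$. We have just seen that $We\neq0$. By \eqref{casimir}, $C_a$ acts on $W$ by $c(\nu)$. Hence $c(\nu)=c(\mu)$.

The head of $e\B(a,a)$ is $L_\mu$, inflated from $\kk\fS_a$. Since $We\ne0$, it is a composition factor of $W$. So $L_\mu$ occurs in the restriction of $W$ to $\fS_a$. Now $\fS_a$ acts transitively on the cap diagrams $a\to b$. Fix one of them, $D$, and embed $\fS_b$ in $\fS_a$ by means of its through strings. Then $W$ is generated over $\kk\fS_a$ by the $L_\nu$-isotypic part of $\kk\fS_b\,D=D\,\kk\fS_b$. So $L_\mu$ occurs in the module induced from $L_\nu$, and Young's branching rule gives $\nu\subset\mu$.
\end{proof}

\begin{lemma}\label{branch}
Suppose $T(\lambda)=\IC(\lambda)$, and let $T(\mu)$ be a summand of $V_\gamma*T(\lambda)$. Then $\mu$ is obtained from $\lambda$ by adding a box to $\lambda^\gamma$ or removing a box from $\lambda^{-\gamma}$.
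\end{lemma}

\begin{proof}
Let $\nu\in\Lambda$ have type $b$. Then $V_\gamma*T(\nu)$ is supported on $X_{\gamma b}$. Over the open stratum, the addition map $X_\gamma\times X_b\to X_{\gamma b}$ is the covering associated with $\fS_b\subset\fS_{\gamma b}$. So the restriction of $V_\gamma*T(\nu)$ to that stratum is the local system induced from $L_\nu$. It follows that a composition factor $\IC(\nu')$ of $V_\gamma*T(\nu)$ has $|\nu'|\le|\nu|+1$, with equality only if $\nu'$ is obtained by adding a box to $\nu^\gamma$.

Now $\IC(\mu)$ is a composition factor of $V_\gamma*T(\lambda)$. Also $\IC(\lambda)$ is a composition factor of $V_{-\gamma}*T(\mu)$, because
\[
\Hom(\IC(\lambda),V_{-\gamma}*T(\mu))=\Hom(V_\gamma*T(\lambda),T(\mu))\ne0 .
\]
So $|\mu|$ and $|\lambda|$ differ by at most one. They are not equal, since there are no diagrams between words whose lengths have different parities. In each of the two remaining cases the first paragraph gives the result.
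\end{proof}

The following proposition is the key step. It is an analogue of \cite[Theorem~5.21]{RS}, by which the level two walled Brauer algebra is semisimple when $|p-q|$ is large.

\begin{proposition}\label{split}
Let $l\ge0$, and let $\Gamma_0=-\Gamma_0$ be a finite set of nonzero elements of $\Gamma$. There is $\lambda\in\Lambda$, with $\lambda^\gamma$ empty for $\gamma\notin\Gamma_0$, such that $T(\lambda)*V_a$ is semisimple for every word $a$ in $\Gamma_0$ with $|a|\le l$. It can be chosen to depend only on $\Gamma_0$, $l$ and $\delta$.
\end{proposition}

\begin{proof}
Put $\kappa=|\delta|+1$ and $h=l+\kappa$. Choose an integer $w$ with
\begin{equation}\label{wide}
w-l-2h-\kappa>l(\kappa+2h+2l).
\end{equation}
For each $\gamma\in\Gamma_0$, let $\lambda^\gamma$ be the rectangle with $h$ rows and $w$ columns. Let $\mu$ be obtained from $\lambda$ by at most $l$ additions or removals of a box in these components. We claim that $\mu$ is isolated.

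Let $\nu\subsetneq\mu$. Then $c(\mu)-c(\nu)$ is the sum of the weights $\delta_\gamma+2(j-i)$ of the boxes of $\mu$ outside $\nu$. At most $l$ boxes of $\mu$ lie below row $h$. They satisfy $j\le l$ and $h<i\le h+l$, so their weights are negative and at least $-(\kappa+2h+2l)$. A row $i\le h$ of $\mu^\gamma$ has length $j_1\ge w-l$. If it contains boxes outside $\nu$, these occupy columns $j_0,\dots,j_1$ for some $j_0$, and their total weight is
\[
(j_1-j_0+1)(\delta_\gamma+j_0+j_1-2i)\ge w-l-2h-\kappa .
\]
By \eqref{wide}, $c(\mu)-c(\nu)$ is positive if there is such a row. Otherwise it is negative. This proves the claim.

By Lemma~\ref{isolated}, $T(\mu)=\IC(\mu)$ for all these $\mu$. By Lemma~\ref{branch} and induction on $|a|$, the object $T(\lambda)*V_a$ is a direct sum of them.
\end{proof}

Recall that a fully faithful symmetric monoidal functor $\cT\to\cV$ to a tensor category is an \emph{abelian envelope} if it has the following universal property. For every tensor category $\mathcal C$, restriction identifies the exact linear symmetric monoidal functors $\cV\to\mathcal C$ with the faithful linear symmetric monoidal functors $\cT\to\mathcal C$. This determines $\cV$ up to equivalence. We use the following criterion \cite[Theorem~2.2.1 and \S2.5]{CEOP}. Suppose $\cT\subset\cV$ is a full monoidal subcategory closed under duals, direct sums and summands. If every object of $\cV$ is a quotient of an object of $\cT$, then $\cV$ is the abelian envelope of $\cT$. Tensoring with a splitting object, as in the proof below, is a device from \cite{EHS,Co}.

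We can now prove our main result.

\begin{theorem}\label{satake} {\rm(Geometric Satake equivalence)}
Let $M$ be a simply connected closed smooth manifold whose dimension is a positive multiple of $4$, let $\delta=\chi(M)$, and let $\kk$ have characteristic zero. For every abelian group $\Gamma$, the tensor category $\cP(\Gamma[M])$ is the abelian envelope of the additive Karoubi envelope of $\B_\Gamma(\delta)$. In particular,
\[
\cP(\Z/3[M])\simeq\Rep^{\rm ab}(GL_\delta),\qquad\cP(\Z/2[M])\simeq\Rep^{\rm ab}(O_\delta),
\]
where $\Rep^{\rm ab}$ denotes the abelian envelope of Deligne's category. Every $\delta\in\Z$ occurs.
\end{theorem}

\begin{proof}
Let $A\in\cP$. Each composition factor $\IC(\mu)$ of $A$ is a subquotient of $V_a$, where $a$ is the type of $\mu$. By Proposition~\ref{split} there is a nonzero $T\in\cT$ such that $T*V_a$ is semisimple for these finitely many words. Convolution is exact, so $T*\IC(\mu)$ is a subquotient of $T*V_a$, hence a summand, and so lies in $\cT$. By Lemma~\ref{ext}, $T*A\in\cT$.

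The evaluation $T^\vee*T\to\one$ is nonzero, and is therefore an epimorphism since $\one$ is simple. So $A$ is a quotient of $T^\vee*T*A\in\cT$, and the criterion applies. By definition, $\cT$ is $\Rep(GL_\delta)$ for $\Gamma=\Z/3$ and $\Rep(O_\delta)$ for $\Gamma=\Z/2$. The last assertion is Example~\ref{manifolds}.
\end{proof}

We end the section with two translations between the topology of $\pi_a$ and the representation theory of $\B(a,a)$. For $\nu$ of type $b$, put $W_a(\nu)=\Hom(\cH_b(V_a),L_\nu)$. By \eqref{cell}, this is the cell module labelled by $\nu$. For a summand $T(\mu)$ of $V_a$ with idempotent $e$, let $D_a(\mu)$ be the head of $e\B(a,a)$. These are all the irreducible modules.

\begin{corollary}\label{decomp}
\begin{enumerate}
\item The decomposition number $[W_a(\nu):D_a(\mu)]$ is the multiplicity of $L_\nu$ in $\cH^{-d|\nu|}(T(\mu))|_{S_b}$.
\item The Springer sheaf $V_a$ is semisimple if and only if the algebra $\B(a,a)$ is semisimple.
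\end{enumerate}
\end{corollary}

\begin{proof}
Both numbers in (1) equal $\dim W_a(\nu)e$. In (2), one implication is clear. If $V_a$ is not semisimple, then by Lemma~\ref{isolated} some summand $T(\mu)$ has a nonzero, non-invertible endomorphism $T(\mu)\to\IC(\nu)\to T(\mu)$. The local algebra $e\B(a,a)e$ then has nonzero radical.
\end{proof}

\section{Super Schur--Weyl duality via hypercohomology}

In this section $\kk=\C$, $\Gamma=\Z$, and $M$ is simply connected. We relate perverse sheaves on $\Z[M]$ to general linear Lie superalgebras.

Write $V=V_1$, so that $V^\vee=V_{-1}$. Let $\cP^l$ be the full subcategory of subquotients of finite sums of the sheaves $V^{*r}*(V^\vee)^{*t}$ with $r+t\le l$. Put $\cP^\infty=\bigcup_l\cP^l$. Let $\cT^\infty\simeq\Rep(GL_\delta)$ be the category of summands of finite sums of these sheaves, for all $r,t$.

Apply Proposition~\ref{split} with $\Gamma_0=\{1,-1\}$. It gives a nonzero object $T_l\in\cT^\infty$ such that $T_l*A$ is semisimple and lies in $\cT^\infty$ for every $A\in\cP^l$. As an object of $\Rep(GL_\delta)$, it depends only on $l$ and $\delta$. Put $Q_l=T_l^\vee*T_l$. Evaluation and coevaluation exhibit each $A\in\cP^l$, functorially, as the image of a morphism of $\cT^\infty$:
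\begin{equation}\label{image}
Q_l*A\twoheadrightarrow A\hookrightarrow Q_l^\vee*A .
\end{equation}
So the tensor category $\cP^\infty$ is the abelian envelope of $\Rep(GL_\delta)$ as well.

The simple objects of $\cP^l$ are the $\IC(\lambda)$ for the bipartitions $\lambda=(\lambda^1,\lambda^{-1})$ with $|\lambda|\le l$. Indeed, these clearly belong to $\cP^l$. Conversely, by \eqref{image} a simple object $\IC(\lambda)$ of $\cP^l$ is a quotient of $V_a$ for some word $a$ in $\pm1$. If $b$ is the type of $\lambda$, then \eqref{cell} shows that there is a cap diagram $a\to b$. So the letters of $b$ are $\pm1$.

Let $\Rep^l(\gl_{m|n})$ be the category of subquotients of finite sums of mixed tensor powers of $\C^{m|n}$ of total degree at most $l$. We need the following stabilization theorem \cite[Sections~7--9]{EHS}, stated for our model $\cP^\infty$ of the envelope. For $m-n=\delta$ there is a symmetric monoidal functor $F_{m,n}$ from $\cP^\infty$ to $\gl_{m|n}$-modules which sends $V$ to $\C^{m|n}$. If $m,n$ are large compared with $l$, it restricts to an equivalence $\cP^l\simeq\Rep^l(\gl_{m|n})$.

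\begin{theorem}\label{super}
Let $m$ and $n$ be the sums of the even and of the odd Betti numbers of $M$.
\begin{enumerate}
\item Hypercohomology lifts to a symmetric monoidal functor from $\cP^\infty$ to $\gl_{m|n}$-modules, sending $V$ to $H^*(M)=\C^{m|n}$. The Springer action of $\B_{r,t}(m-n)$ on $H^*(M^{r+t})$ is its usual action on mixed tensor space.
\item Given $\delta$ and $l$, this functor restricts to an equivalence $\cP^l\simeq\Rep^l(\gl_{m|n})$ whenever $m$ is sufficiently large. The irreducible modules of $\Rep^l(\gl_{m|n})$ are then exactly the intersection cohomology groups $H^*(\IC(\lambda))$, where $\lambda$ runs over the bipartitions with $|\lambda|\le l$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The Lie algebra object $\mathfrak g=V*V^\vee$ acts on $V$, on $V^\vee$ and on their products, and diagrams commute with this action. This gives a natural transformation $\mathfrak g*A\to A$ on $\cT^\infty$. Every object of $\cP^\infty$ is the cokernel of a morphism of $\cT^\infty$, and every morphism lifts to suitable covers by objects of $\cT^\infty$. So the transformation extends uniquely to $\cP^\infty$. The module axiom and the Leibniz rule pass to quotients. Now apply the symmetric monoidal functor $H^*$, which sends $\mathfrak g$ to $\gl(H^*(M))=\gl_{m|n}$. The last assertion holds because $H^*$ preserves symmetries, evaluations and coevaluations.

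(2) Choose $k$, depending only on $l$ and $\delta$, such that \eqref{image} lies in $\cP^k$ for all $A\in\cP^l$. The object $T_k$ is a summand of some $V_a$. If $m\ge|a|$, then $\B(a,a)$ acts faithfully on mixed tensor space, as one sees by placing distinct even basis vectors on the strings of a diagram. In that case $H^*(T_k)\ne0$.

Let $\xi$ be a short exact sequence in $\cP^k$. Then $T_k*\xi$ splits, because its middle term is semisimple. So $H^*(T_k)\otimes H^*(\xi)$ is exact, and hence so is $H^*(\xi)$. Thus for large $m$ both $H^*$ and $F_{m,n}$ are exact on $\cP^k$. They are isomorphic on $\cT^\infty$, by the universal property of $\Rep(GL_\delta)$. By \eqref{image} they are isomorphic on $\cP^l$, and the stabilization theorem gives the result.
\end{proof}

We turn to the level two walled Brauer algebra $\B^{p,q}_{r,t}(m,n)$. Let $K$ be the Kac module of $\gl_{m|n}$ with highest weight $(p,\dots,p\,|-q,\dots,-q)$, and put $U=\C^{m|n}$. Suppose $p-q\in\Z$. Then $K$ is typical, and hence irreducible, exactly when $p-q\ge n$ or $p-q\le-m$. If moreover $r+t\le\min\{m,n\}$, then Rui and Su \cite[Theorem~5.16, Corollary~5.18]{RS} prove that
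\begin{equation}\label{RS}
\B^{p,q}_{r,t}(m,n)\cong\End_{\gl_{m|n}}(U^{\otimes r}\otimes K\otimes(U^*)^{\otimes t}),
\end{equation}
and that this algebra has dimension $2^{r+t}(r+t)!$. It has an anti-involution, so the side on which it acts does not matter. In the next theorem, $m$ and $n$ need not be the Betti sums of $M$.

\begin{theorem}\label{leveltwo}
Let $m,n\ge1$ satisfy $m-n=\chi(M)$, let $r+t\le\min\{m,n\}$, and let $p-q\in\Z$ be such that $K$ is typical. Define $\lambda\in\Lambda$ to have a single nonempty component, namely
\[
\lambda^1=((p-q)^m)\ \text{ if }p-q\ge n,\qquad\lambda^{-1}=(n^{q-p})\ \text{ if }p-q\le-m .
\]
Then $\B^{p,q}_{r,t}(m,n)\cong\End\big(V^{*r}*\IC(\lambda)*(V^\vee)^{*t}\big)$.
\end{theorem}

\begin{proof}
Let $\rho$ be the rectangle in question, and let $\mathbb S_\rho$ be its Schur functor. Put $(V',U')=(V,U)$ in the first case and $(V',U')=(V^\vee,U^*)$ in the second. By Theorem~\ref{springer}, the endomorphism algebras of the powers of $V'$ are group algebras of symmetric groups. So Corollary~\ref{decomp}(2) gives $\IC(\lambda)=\mathbb S_\rho V'$.

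By \cite{BR,Se}, $\mathbb S_\rho U$ is irreducible. In the first case its highest weight is $(p-q,\dots,p-q\,|\,0,\dots,0)$. In the second case it is the typical Kac module of highest weight $(n,\dots,n\,|\,q-p-m,\dots,q-p-m)$, whose dual has highest weight $(0,\dots,0\,|\,p-q,\dots,p-q)$. In both cases $\mathbb S_\rho U'$ is the tensor product of $K$ with a one dimensional module. So the symmetric monoidal functor on $\cT^\infty$ which sends $V$ to $U$ induces an algebra homomorphism from the endomorphism algebra in the theorem to \eqref{RS}.

Put $l=r+t$. By rigidity, this homomorphism is identified, as a linear map, with
\[
\End((V')^{*l}*\mathbb S_\rho V')\longrightarrow\End_{\gl_{m|n}}((U')^{\otimes l}\otimes\mathbb S_\rho U').
\]
It is surjective, because permutations span the endomorphisms of every tensor power of $U'$ \cite{BR,Se}. Its source has dimension $\sum_\mu(f^{\mu/\rho})^2$. Here $\mu$ runs over the partitions obtained by adding $l$ boxes to $\rho$, and $f^{\mu/\rho}$ counts standard skew tableaux. Both sides of $\rho$ have length at least $l$, so $\mu/\rho$ is an arbitrary pair of partitions of total size $l$. The sum is therefore
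\[
\sum_{j=0}^l\binom lj^2j!\,(l-j)!=2^l\,l!,
\]
which is the dimension of the target.
\end{proof}

\section{Tensor categories in positive characteristic}

In this last section $\kk$ is algebraically closed of characteristic $p>0$, and $M$ is as in Section~3. We show that Theorem~\ref{tensor} leads beyond the categories which interpolate supergroups.

We first recall the Frobenius functor of Etingof and Ostrik \cite{EO}. For an object $A$ of a tensor category $\mathcal C$, let $\sigma$ be the cyclic permutation of $A^{\otimes p}$, and put $\partial=1-\sigma$. Define
\[
\Fr_i(A)=\frac{\ker\partial\cap\im\partial^{i-1}}{\ker\partial\cap\im\partial^{i}},\qquad1\le i\le p-1 .
\]
Let $\mathsf L_1,\dots,\mathsf L_{p-1}$ be the simple objects of the Verlinde fusion category $\mathrm{Ver}_p$. Then $\Fr(A)=\bigoplus_i\Fr_i(A)\boxtimes\mathsf L_i$ is an additive, Frobenius semilinear, monoidal functor $\mathcal C\to\mathcal C\boxtimes\mathrm{Ver}_p$. The category $\mathcal C$ is called \emph{Frobenius exact} if $\Fr$ is exact. In that case $\Fr$ is faithful.

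\begin{theorem}\label{frob}
The tensor category $\cP(\Z/p[M])$ is not Frobenius exact. Consequently it has no exact linear symmetric monoidal functor to a semisimple tensor category, or to an ultraproduct of categories of representations of affine supergroup schemes.
\end{theorem}

\begin{proof}
Let $V=V_1$ and $a=(1^p)$, and put $X^\circ=X_a\setminus\{0\}$. Let $Y\subset M^p$ be the complement of the small diagonal. The small diagonal maps to $0$. A point $x\in Y$ has all multiplicities less than $p$, so $\pi_a(x)$ is nonzero and determines $x$ up to order. Hence $\pi_a^{-1}(X^\circ)=Y$. The cyclic group $C_p$ acts freely on $Y$, and $\pi_a$ induces a proper map with finite fibres $f:Y/C_p\to X^\circ$.

A finite dimensional $\kk C_p$-module $E$ defines a local system $L_E$ on the oriented manifold $Y/C_p$, which has dimension $2dp$. Put $G(E)=f_*L_E[dp]$. Then $G(\kk C_p)=V^{*p}|_{X^\circ}$, with $\sigma$ acting as a generator of $C_p$. Each $G(E)$ is concentrated in degree $-dp$. It is smooth, because $E$ is the cokernel of a map of free modules and $f_*$ is exact. Since $\DD G(E)\cong G(E^*)$, it is perverse. Thus $G$ is an exact functor to perverse sheaves on $X^\circ$.

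The subquotients defining $\Fr_i$ vanish on the free module $\kk C_p$, and restriction to $X^\circ$ is exact. So each $\Fr_i(V)$ is supported at $0$, and is therefore a sum of copies of $\one$. This means that $\Fr(V)$ lies in the fusion category $\mathrm{Ver}_p$. Hence $\dim\End(\Fr(V)^{\otimes r})$ grows at most exponentially in $r$. On the other hand, $\dim\End(V^{*r})\ge r!$ by Theorem~\ref{springer}. So $\Fr$ is not faithful, and hence not exact.

For the last assertion, note that the functors $\Fr_i$ commute with exact symmetric monoidal functors, and that such functors reflect exactness. The $\Fr_i$ are exact on a semisimple category. They are therefore exact on representations of a supergroup scheme, and on any ultraproduct of such categories.
\end{proof}

\end{document}
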